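\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\msi}{\operatorname{SS}^{\infty}}
\newcommand{\run}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{Tight contact manifolds containing a plastikstufe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
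We show that a plastikstufe need not make a contact manifold overtwisted: in every odd dimension at least seven there is a compact tight contact manifold with convex boundary which contains one. As corollaries we (i) show that the $h$-principle fails for contact structures containing a plastikstufe and (ii) prove that, in dimensions seven and nine, a small tubular neighborhood of a plastikstufe is universally tight if and only if the core is not aspherical.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In dimension three the overtwisted disk does two jobs: it obstructs symplectic fillings \cite{Gr85}, and it makes contact structures flexible \cite{El89}. In higher dimensions these jobs went to different objects. Niederkr\"uger \cite{Ni06}, developing an idea of Gromov, introduced the {\em plastikstufe}, a family of overtwisted $2$-disks, and proved that it obstructs semipositive strong fillings. Later Borman, Eliashberg, and Murphy \cite{BEM15} found a disk which triggers the $h$-principle. Manifolds containing their disk are called {\em overtwisted}, and all others {\em tight}. Every overtwisted manifold contains a plastikstufe. The converse, which would reunite the two notions, is known under restrictions on the plastikstufe and has been announced in general.

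The converse is also what one would want when studying contact manifolds through convex hypersurfaces and open books, following Honda-Huang \cite{HH19} and Breen-Honda-Huang \cite{BHH23}. It would let us recognize overtwistedness from any family of three-dimensional overtwisted pictures. We prove here that it is false.

\subsection{Main result}

Throughout, the contact manifolds of interest have dimension $2n+1$ and $N$ is a closed connected Riemannian manifold of dimension $n-1$. We write $D^*_\ve N\subset T^*N$ for the open disk bundle of radius $\ve$, with coordinates $(q,p)$ and Liouville form $\lambda=p\,dq$.

\begin{defn}
Let $D_{\rm ot}\subset(\R^3,\ker\alpha_{\rm ot})$ be the standard overtwisted disk. A {\em plastikstufe with core $N$} is a submanifold whose contact germ is that of $D_{\rm ot}\times N$ in $(\R^3\times T^*N,\ker(\alpha_{\rm ot}+\lambda))$. It is {\em small} if it lies in a smooth ball.
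\end{defn}

\begin{theorem}\label{thm:main}
For every $n\geq 3$ there is a compact tight contact manifold of dimension $2n+1$, with Weinstein convex boundary, which contains a plastikstufe with core $S^{n-1}$.
\end{theorem}

This is a consequence of a statement about a large class of cores. Consider the following two conditions:
\begin{itemize}
\item[(C1)] Some element of $\pi_2(N)$ is nonzero in $H_2(N;\Z)$.
\item[(C2)] For some $\ell\geq 3$ there are maps $S^\ell\to N\to S^\ell$ whose composition has odd degree.
\end{itemize}

\begin{theorem}[Thin products are tight]\label{thm:thin}
There is an overtwisted contact form $\alpha$ on $X=S^3$ with the following property. If $N$ satisfies (C1) or (C2), then
\[
M_\ve=(X\times D^*_\ve N,\ \ker(\alpha+\lambda))
\]
is tight for all sufficiently small $\ve>0$. In particular, every plastikstufe with core $N$ has a tight neighborhood.
\end{theorem}

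These statements should be compared with the known positive results.

\begin{theorem}[\cite{MNPS13,CMP19,CNE25}]\label{thm:known}
A contact manifold of dimension at least five is overtwisted if it contains
\begin{enumerate}
\item a small plastikstufe with spherical core and trivial rotation, or
\item a plastikstufe whose core is a torus.
\end{enumerate}
\end{theorem}

In dimension five the core is a circle, so by (2) the bound $n\geq3$ in Theorem~\ref{thm:main} is sharp. Theorem~\ref{thm:main} also shows that the hypotheses on the embedding in (1) cannot be dropped.

\begin{remark}
The preprint \cite{Hua16} asserts that any plastikstufe, in any dimension, implies overtwistedness, and this assertion is quoted in \cite{CMP19}. Theorem~\ref{thm:main} contradicts it in dimensions at least seven. It does not conflict with Theorem~\ref{thm:known}: our plastikstufes are not small, and tori satisfy neither (C1) nor (C2).
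\end{remark}

Our examples have nonempty boundary. This is enough to decide whether the germ of a plastikstufe is overtwisted, but we have not been able to answer the following.

\begin{question}
Is there a {\em closed} tight contact manifold containing a plastikstufe? Is there a tight contact manifold containing a {\em small} plastikstufe?
\end{question}

\subsection{Some corollaries}

The first corollary says that a plastikstufe does not provide flexibility.

\begin{cor}\label{cor:hp}
For every $n\geq3$ there are two contact structures on a compact $(2n+1)$-manifold which agree near the boundary and near a common plastikstufe, and are homotopic as almost contact structures relative to these sets, but are not contactomorphic.
\end{cor}

The second gives a complete answer, after passing to universal covers, in the two lowest dimensions left open by Theorem~\ref{thm:known}.

\begin{cor}\label{cor:dichotomy}
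Let $2n+1=7$ or $9$. A sufficiently small tubular neighborhood of a plastikstufe with core $N$ has tight universal cover if and only if $N$ is not aspherical.
\end{cor}

\subsection{Review of related work}

The role of the size of a neighborhood of an overtwisted submanifold was discovered by Niederkr\"uger-Presas \cite{NP10}. By \cite{CMP19} large neighborhoods are overtwisted, so $M_\ve$ is overtwisted for large $\ve$. The closest precursor of Theorem~\ref{thm:thin} is the result of Hern\'andez-Corbato, Mart\'in-Merch\'an, and Presas \cite{HMP20} that $X\times D^2(\ve)$ is tight for small $\ve$. The usual way to prove such a statement is to embed the neighborhood in a closed manifold which is fillable or has no contractible Reeb orbits. For a plastikstufe, \cite{Ni06} and \cite{AH09} stand in the way.

We use microlocal sheaves with twisted coefficients instead. The guiding fact is that symplectic cohomology of $T^*N$ can vanish once the coefficients are twisted \cite{Ri09,AFO17}. Twisting was used by Murphy-Siegel \cite{MS18} to detect rigidity which ordinary coefficients miss, and its relevance here is suggested by the exactness hypothesis in the filling obstruction of \cite{MNW13}. On the sheaf side we borrow the notion of torsion from Tamarkin \cite{Ta18}, the doubling construction from Guillermou \cite{Gu23}, the colimit over wrappings from Kuo \cite{Ku23}, and the obstruction for stabilized fronts from Shende-Treumann-Zaslow \cite{STZ17}. What we add is a way to glue sheaves across a negative Dehn twist, which yields a Legendrian isotopy invariant in $M_\ve$.

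\run{Organization of the paper.} Section~\ref{sec:prelim} collects what we need about sheaves and loose Legendrians. In Section~\ref{sec:outline} we construct $(X,\alpha)$ and reduce the main theorems to three steps. These are carried out in Sections~\ref{sec:cut}, \ref{sec:twist}, and \ref{sec:seam}. The corollaries are proved in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted sheaves}

Fix a field $\kk$ and a nonzero commutative dg $\kk$-algebra $R$. A {\em sheaf} is a sheaf of $R$-modules in the dg sense, with no boundedness or finiteness condition. The results of \cite{KS90,GKS12} quoted below hold in this generality; see \cite{RS18,JT17,NS20}.

A {\em twisting} of $N$ is a map $\g:N\to B^2GL_1(R)$. It defines a locally constant sheaf of categories with fiber $\operatorname{Mod}_R$, and hence a notion of {\em twisted sheaf} on any product $U\times N$. Over a contractible open subset of $N$, a twisted sheaf is an ordinary sheaf. For $R=\mathbb C$ these are the classical sheaves twisted by a class in $H^2(N;\mathbb C^*)$. For $N=S^\ell$, a twisted sheaf consists of sheaves over the two hemispheres, identified near the equator after tensoring with an invertible local system $\mathcal E$ on $S^{\ell-1}$.

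\begin{defn}
A twisting is {\em obstructing} if every locally constant twisted sheaf on $N$ is zero.
\end{defn}

\begin{lemma}\label{lem:obstructing}
If $N$ satisfies (C1) or (C2), then it has an obstructing twisting for a suitable $R$. The pullback of this twisting to any cover of $N$ is also obstructing.
\end{lemma}

\begin{proof}
We first find a twisting $\g$ and a map $j:S^\ell\to N$, $\ell\geq2$, such that the local system $\mathcal E$ describing $j^*\g$ satisfies
\[
\Gamma(S^{\ell-1};V\otimes\mathcal E)=0\quad\text{for every $R$-module $V$.}
\]
In case (C1), let $R=\mathbb C$ and let $j$ be the given $2$-sphere. Choose $\g\in H^2(N;\mathbb C^*)=\operatorname{Hom}(H_2(N),\mathbb C^*)$ with value $t\neq1$ on $j$. Then $\mathcal E$ has monodromy $t$, and the cohomology is, up to shift, the cone of $t-1$ on $V$.

In case (C2), let $R=\mathbb F_2[u^{\pm1}]$ with $u$ in homological degree one. The group $\pi_\ell(B^2GL_1(R))=\pi_{\ell-2}(R)$ has order two and is generated by $u^{\ell-2}$. Let $\g$ be the composition of the given map $N\to S^\ell$ with this generator, and let $j$ be the other given map. As the degree is odd, $j^*\g$ is again the generator. The cohomology is, up to shift, the cone of $u^{\ell-2}$ on $V$. In both cases the cone vanishes.

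A locally constant twisted sheaf with stalk $V$ pulls back to a constant sheaf on each hemisphere. Hence $V\otimes\mathcal E$ is constant, and $V$ is a summand of its cohomology. So $V=0$. The last assertion holds because $j$ lifts to every cover.
\end{proof}

From now on we fix an obstructing twisting of $N$, and {\em all sheaves on products $U\times N$ are twisted.}

\subsection{Microsupports and contact isotopies}

We write $\ms(F)$ for the microsupport of $F$ and $\msi(F)$ for the corresponding subset of the cosphere bundle. Both are local notions, so they make sense for twisted sheaves. We use the following standard facts.

\begin{itemize}
\item[(S1)] The microsupport of a cone, or of an arbitrary direct sum, lies in the closure of the union of the microsupports. A sheaf is locally constant if and only if $\msi(F)=\varnothing$. Since the twisting is obstructing, {\em a sheaf on $U\times N$ with $\msi(F)=\varnothing$ is zero.}

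\item[(S2)] Sheaves on two open sets can be glued along any isomorphism over the intersection. Compatible morphisms can be glued as well.

\item[(S3)] Let $C$ be an abelian Lie group, $\K$ a sheaf of $\kk$-modules on $C$, and $F$ a compactly supported sheaf on $C\times N$. The convolution in the variable $C$ satisfies
\[
\ms(\K*F)\subset\{(w+w',\eta;q,p)\mid (w,\eta)\in\ms(\K),\ (w',\eta;q,p)\in\ms(F)\}.
\]
See \cite[Propositions 5.4.1 and 5.4.4]{KS90}.

\item[(S4)] (Guillermou-Kashiwara-Schapira \cite{GKS12}.) Let $H$ be a Hamiltonian on a punctured cotangent bundle, homogeneous of degree one and possibly time-dependent, whose support has compact projection to the base. There is a unique family of invertible kernels $K^H_t$, with $K^H_0$ the identity, which moves microsupports by the flow of $-H$. It does not change a sheaf away from the projection of the support of $H$. Over an open subset of the base, $K^H_t$ depends only on the restriction of $H$ to the trajectories ending over that subset. If $H\geq0$, there are {\em continuation maps} $K^H_t\to K^H_{t'}$ for $t\geq t'$, compatible with composition.

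\item[(S5)] The same holds when $H$ is the norm of a complete Riemannian metric of bounded geometry. For small $r>0$, the kernel $K^H_r$ is then the constant sheaf on $\{d\leq r\}$, where $d$ is the distance, and $K^H_r\to K^H_0$ is restriction to the diagonal.
\end{itemize}

The kernels in (S4) and (S5) are compositions of short-time kernels. A short-time kernel is supported near the diagonal, where the two pullbacks of the twisting are canonically identified. Thus the same construction produces twisted kernels, which act on twisted sheaves with the same properties.

\subsection{Stabilized fronts}

Let $\Lambda_0\subset J^1\R^n$ be the standard Legendrian unknot, whose front consists of two sheets joined along a cusp edge. Let $\Lambda_1$ be its stabilization, obtained by pushing the lower sheet through the upper one over a compact domain of Euler characteristic zero near the cusp edge. Then $\Lambda_1$ is loose and formally isotopic to $\Lambda_0$; see \cite{Mu12} and \cite[Chapter 7]{CE12}. We need two flexibility theorems in dimension at least five:
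\begin{itemize}
\item[(F1)] A contact manifold is overtwisted if and only if its standard Legendrian unknot is loose \cite[Theorem 1.1]{CMP19}.
\item[(F2)] Connected loose Legendrians which are formally isotopic are Legendrian isotopic \cite{Mu12}.
\end{itemize}

\begin{lemma}[cf.\ \cite{STZ17}]\label{lem:fronts}
There is a compactly supported sheaf on $\R^{n+1}$ with $\msi=\Lambda_0$. No sheaf on a neighborhood of the front of $\Lambda_1$ has $\msi=\Lambda_1$.
\end{lemma}

\begin{proof}
For $\Lambda_0$, take the constant sheaf on the half-open region between the two sheets.

Suppose $\msi(F)\subset\Lambda_1$. Crossing a sheet vertically gives a map of stalks, whose cone is the microstalk along that sheet. Next to the cusp edge, the composite map across both sheets is an isomorphism. This remains true as we move from the cusp edge to a point where the two sheets cross. There the stalks in the four quadrants form a bicartesian square, so the cone of the composite map is the direct sum of the two microstalks. Both therefore vanish, and $\msi(F)\neq\Lambda_1$.
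\end{proof}

\section{Proof of tightness}\label{sec:outline}

In this section we prove Theorems~\ref{thm:main} and \ref{thm:thin}, assuming Theorems~\ref{thm:cut}, \ref{thm:twist}, and \ref{thm:seam}.

\run{Idea of proof.} We obtain $X$ by cutting the unit cotangent bundle of $S^2$ over the equator and regluing with a power of a Dehn twist. Then $M_\ve$ is a union of two open subsets of cosphere bundles. We describe a Legendrian by a sheaf in each chart, and require the two sheaves to match along a seam. An isotopy far from the seam acts on one of the sheaves by (S4), so it is enough to be able to move the seam.

The Dehn twist acts on compactly supported sheaves by convolution (Step 2). Its kernel has unbounded support, so a priori it does not act on sheaves given only near the seam. The obstructing twisting and the smallness of $\ve$ allow us to cut such sheaves off without leaving the region where the twist is defined (Step 1). This makes the action local, and the seam can be moved (Step 3). The resulting invariant distinguishes $\Lambda_0$ from $\Lambda_1$.

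\subsection{The model}\label{sub:model}

Let $C=(\R/\Z)\times\R$ be the flat cylinder, with points $w=(x,z)$ and covectors $\eta=(\eta_x,\eta_z)$. Fix a smooth function $h:\R\to\R$ with $h(y)=0$ for $y\leq-1$, $h(y)=y$ for $y\geq1$, and $h''>0$ on $(-1,1)$. For $\eta\neq0$ define $v(\eta)\in C$ by
\[
v(\eta)=\big(h'(y),\ h(y)-yh'(y)\big),\qquad y=\eta_x/\eta_z,
\]
when $\eta_z>0$, and by $v(\eta)=0$ otherwise. This is smooth, since $v(\eta)=0$ in $C$ whenever $|y|\geq1$. As $y$ runs over $[-1,1]$, the point $v$ traces the graph of a concave function $a:[0,1]\to[0,\frac12]$ of slope $-y$, with $a(0)=a(1)=0$. We have $\eta\cdot dv=0$, so
\[
\sigma(w,\eta)=(w+v(\eta),\eta)
\]
preserves both $\eta\,dw$ and $|\eta|$. It changes $z$ by at most $\frac12$. Let $\rho=\sigma^{3}$ or $\sigma^{-3}$, with the sign to be fixed shortly.

Let $E$ be a Riemannian $2$-sphere obtained by capping off $\{|z|\leq200\}\subset C$, and extend $z$ over the caps with $|z|\geq 200$. Put $E_-=\{z<100\}$ and $E_+=\{z>-100\}$. Define $X$ by gluing the unit cotangent bundles $S^*E_-$ and $S^*E_+$, where a point of $S^*E_-$ over the cylinder is identified with its image under $\rho$ whenever this image lies in $S^*E_+$. Then $X$ is a closed $3$-manifold, and the canonical forms glue to a contact form $\alpha$.

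\begin{lemma}
For one of the two signs, $(X,\ker\alpha)$ is an overtwisted $3$-sphere.
\end{lemma}

\begin{proof}
The subset $\{\eta_z>0\}$ of $S^*C$ is the contactization of an annulus, with contact form $dz+y\,dx$. On it, $\sigma$ is the lift of the Dehn twist $(x,y)\mapsto(x+h'(y),y)$. Thus $X$ is obtained from $S^*E$ by cutting along the annulus $\{z=0,\ \eta_z>0\}$ and regluing by three Dehn twists, which are right- or left-handed according to the sign. This annulus is a page of the Birkhoff open book of $S^*S^2$, whose monodromy is the square of the right-handed twist $\tau$. So $X$ is supported by an annular open book with monodromy $\tau^5$ or $\tau^{-1}$. The second is the negative stabilization of the trivial open book of $S^3$.
\end{proof}

We fix this sign. The manifold $M_\ve$ is the union of two charts
\[
M_\pm=S^*E_\pm\times D^*_\ve N=\{|p|<\ve|\eta|\}\subset S^*(E_\pm\times N).
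\]
The transition map is $\rho$, acting trivially on $T^*N$. Note that it does not extend to the covectors with $\eta=0$.

\subsection{Three main steps}

For an interval $I$, ``over $I$'' means on the set $\{z\in I\}$.

\begin{defn}
A sheaf on an open subset of $C\times N$ is {\em $\delta$-thin} if its microsupport lies in $\{|p|\leq\delta|\eta|\}$, and {\em thin} if it is $\delta$-thin for some $\delta$. We write $\T$ for the category of thin sheaves on $C\times N$ with compact support.
\end{defn}

\run{Step 1: Cutting off thin sheaves.} Extension by zero destroys thinness, as it creates microsupport with $\eta=0$ and $p\neq0$. In Section~\ref{sec:cut} we find a substitute. This is the only place where $\ve$ has to be small.

\begin{theorem}\label{thm:cut}
There is $\ve_0>0$ such that the following holds for $\ve\leq\ve_0$. Let $F$ be an $\ve$-thin sheaf over a bounded interval $(b,b')$, where $b'-b>2$. Then there are a sheaf $G\in\T$, supported over a compact subinterval of $(b,b')$, and a morphism $F\to G$ over $(b,b')$ which is an isomorphism over $(b+1,b'-1)$.
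\end{theorem}

\run{Step 2: Quantizing the Dehn twist.} The next result is proved in Section~\ref{sec:twist}.

\begin{theorem}\label{thm:twist}
There is an exact autoequivalence $\Phi$ of $\T$ such that $\msi(\Phi F)=\sigma(\msi(F))$ for all $F\in\T$.
\end{theorem}

Let $\Psi=\Phi^{\pm3}$ be the power corresponding to $\rho$.

\run{Step 3: Moving the seam.} For a closed Legendrian $\Lambda\subset M_\ve$, write $\Lambda_\pm=\Lambda\cap M_\pm\subset S^*(E_\pm\times N)$.

\begin{defn}\label{def:quant}
Let $c\in\{-40,40\}$. A {\em quantization of $\Lambda$ with seam $c$} is a triple $(F_-,G,F_+)$, where:
\begin{enumerate}
\item $F_-$ is a sheaf on $\{z<c+10\}\subset E_-\times N$, and $\msi(F_-)=\Lambda_-$ over this set;
\item $F_+$ is a sheaf on $\{z>c-10\}\subset E_+\times N$, and $\msi(F_+)=\Lambda_+$ over this set;
\item $G\in\T$, and over $(c-5,c+5)$ we have $G\cong F_-$ and $\Psi G\cong F_+$.
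\end{enumerate}
\end{defn}

In Section~\ref{sec:seam} we deduce the following from Steps 1 and 2.

\begin{theorem}\label{thm:seam}
If $\ve\leq\ve_0$, then the existence of a quantization is independent of the seam and is invariant under Legendrian isotopy in $M_\ve$.
\end{theorem}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Choose an obstructing twisting by Lemma~\ref{lem:obstructing}, and let $\ve\leq\ve_0$. Take a small coordinate ball in $E_-\times N$ over $(-70,-60)$, with $z$ as the vertical coordinate. The twisting is trivial on this ball. Draw the fronts of $\Lambda_0$ and $\Lambda_1$ inside it, flat enough that both Legendrians, together with the formal isotopy and a loose chart for $\Lambda_1$, lie in a Darboux ball of $M_-$.

By Lemma~\ref{lem:fronts}, $\Lambda_0$ has a quantization with $G=0$ and $F_+=0$, while $\Lambda_1$ has no quantization. By Theorem~\ref{thm:seam} they are not Legendrian isotopic in $M_\ve$. If $M_\ve$ were overtwisted, then $\Lambda_0$ would be loose by (F1), and hence isotopic to $\Lambda_1$ by (F2). So $M_\ve$ is tight.

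Finally, $X$ contains a standard overtwisted disk, and its product with the zero section is a plastikstufe with core $N$ in $M_\ve$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sphere $N=S^{n-1}$ satisfies (C1) if $n=3$ and (C2) if $n\geq4$. By \cite{HH19}, the closed hypersurface $\{|p|=\ve/2\}\subset M_\ve$ has a $C^0$-small perturbation which is Weinstein convex. The compact region it bounds is tight and contains the plastikstufe.
\end{proof}

\section{Cutting off thin sheaves}\label{sec:cut}

We prove Theorem~\ref{thm:cut}. We first show that continuation maps vanish after a fixed time. This exhibits a thin sheaf, locally, as a summand of one with small support. An Eilenberg swindle then removes the complementary summand.

\subsection{Vanishing of continuation maps}

Let $K_t$, $t\in\R$, be the twisted kernels on $N\times N$ associated with the Hamiltonian $|p|$.

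\begin{lemma}\label{lem:torsion}
There is $s>0$ such that the continuation map $K_s\to K_0$ is zero.
\end{lemma}

\begin{proof}
Let $K_{-\infty}$ be the colimit of the $K_t$ as $t\to-\infty$. We claim that it vanishes. By cofinality, $K_r\circ K_{-\infty}\to K_{-\infty}$ is an isomorphism for every $r\geq0$. Let $F$ be the restriction of $K_{-\infty}$ to a slice $N\times\{q'\}$. By (S5), the map $\Gamma(\overline B_r(q);F)\to F_q$ is an isomorphism for all $q$ and all small $r$. Hence so are the restriction maps between small concentric closed balls. If $d(q,q_0)<r$, then
\[
\{q\}\subset\overline B_{r}(q_0)\subset\overline B_{2r}(q)\subset\overline B_{3r}(q_0).
\]
The two-out-of-six property shows that $\Gamma(\overline B_r(q_0);F)\to F_q$ is an isomorphism. Thus $F$ is locally constant, and it is zero because the twisting is obstructing. This proves the claim.

Fix a small $r>0$. Let $\Delta$ be the diagonal and $U=\{d<r\}$. The twisting of kernels is canonically trivial near $\overline U$. For any kernel $L$, precomposition with $K_r\to K_0$ factors as
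\[
\operatorname{Hom}(K_0,L)=\Gamma_\Delta(L)\longrightarrow\Gamma_c(U;L)\longrightarrow\Gamma_{\overline U}(L)=\operatorname{Hom}(K_r,L),
\]
since $\Delta$ is compact. The middle functor commutes with colimits. As $K_{-\infty}=0$, the class of $K_0\to K_{-t}$ vanishes in $\Gamma_c(U;K_{-t})$ for some $t>0$. Hence $K_r\to K_{-t}$ is zero. Composing with $K_t$ gives the lemma with $s=r+t$.
\end{proof}

On $T^*(C\times N)$ consider the norm
\[
\|(\eta,p)\|_\ve=\sqrt{\ve^2|\eta|^2+|p|^2},
\]
and let $\widetilde K_t$ be the associated kernels.

\begin{lemma}\label{lem:product}
For every $\ve>0$, the continuation map $\widetilde K_s\to\widetilde K_0$ is zero.
\end{lemma}

\begin{proof}
Write $s=jr$ with $j$ an integer and $r$ small. The closed $r$-ball about $(w,q)$ in the product metric contains $\{w\}\times\overline B_r(q)$. By (S5), the map $\widetilde K_r\to\widetilde K_0$ therefore factors through the map $K_r\to K_0$ acting in the variable $N$ alone. Composing $j$ copies, we see that $\widetilde K_s\to\widetilde K_0$ factors through $K_s\to K_0$.
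\end{proof}

\subsection{Proof of Theorem~\ref{thm:cut}}

Set $\ve_0=1/(100s)$. We cut off $F$ near $b$, changing it only over $(b,b+1)$. The same construction near $b'$ then finishes the proof. After a translation, $b=0$.

\run{Doubling.} Choose $\chi:\R\to[0,1]$ supported in $[0.1,0.9]$, equal to $1$ on $[0.3,0.7]$, and with $|\chi'|\leq10$. Let
\[
H=s\,\chi(z)\,\|(\eta,p)\|_\ve,\qquad A=\operatorname{Cone}(K_1^HF\to F).
\]
The sheaf $A$ is supported over $[0.1,0.9]$. Along the flow of $\pm H$, the quantities $|p|$ and $\eta_x$ are constant, and
\[
|\dot z|\leq s\ve\leq0.01,\qquad|\dot\eta_z|\leq10s\,(\ve|\eta|+|p|).
\]
Consider a trajectory starting with $|\eta|=1$ and $|p|\leq\ve$. As long as $|\eta|\leq2$ we have $|\dot\eta_z|\leq30s\ve\leq0.3$. So $0.7\leq|\eta|\leq1.3$ up to time one. It follows that $K_1^HF$ and $A$ are $2\ve$-thin.

Trajectories of duration one which end over $J=(0.4,0.6)$ stay in the region where $\chi=1$. By (S4) and Lemma~\ref{lem:product}, the map $K_1^HF\to F$ is zero over $J$. Thus over $J$ there is a splitting
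\[
A\cong F\oplus F^\dagger
\]
in which the natural map $F\to A$ is the inclusion of the first summand.

\run{The swindle.} Let $A^\infty$ be a countable direct sum of copies of $A$. It is $2\ve$-thin and supported over $[0.1,0.9]$. Over $J$ we have
\[
A^\infty\cong F\oplus(F^\dagger\oplus F)\oplus(F^\dagger\oplus F)\oplus\cdots\cong F\oplus A^\infty.
\]
Use this isomorphism to glue $A^\infty$ over $(0,0.6)$ to $F\oplus A^\infty$ over $(0.4,b')$, and call the result $F'$. It is thin, and it vanishes over $(0,0.1)$.

Over $(0,0.6)$, map $F$ to the first copy of $A$ in $A^\infty$. Over $(0.4,b')$, map $F$ to the first summand of $F\oplus A^\infty$. These maps agree over $J$, so they glue to a morphism $F\to F'$. It is an isomorphism over $(0.9,b')$, where $A^\infty=0$. \qed

\section{Quantizing the Dehn twist}\label{sec:twist}

We prove Theorem~\ref{thm:twist} by writing down the kernel. To invert it, we compose it with its mirror image.

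\subsection{The kernels}

Regard the function $a$ from Section~\ref{sub:model} as a function on $\R/\Z$, and set
\[
A_+=\{z\geq a(x)\},\qquad A_-=\{z\leq-a(x)\},\qquad\Omega=C\setminus(A_+\cup A_-).
\]
Then $A_+\cap A_-=\{0\}$, and $\Omega$ is the homeomorphic image of a bounded open convex set $\widetilde\Omega\subset\R^2$. Define
\[
\K_\pm=\kk_{A_\pm\setminus\{0\}},
\]
the fiber of the restriction map $\kk_{A_\pm}\to\kk_{\{0\}}$. Write $v_+=v$, and let $v_-$ be its conjugate under the reflection $z\mapsto-z$.

Let $\varpi:\R^2\to C$ be the projection, let $B$ be the closure of $-\widetilde\Omega$, and put $\mathcal J=\varpi_!\kk_B[2]$. The constant sheaf on a bounded open convex set is invertible for convolution, with $\kk_{\widetilde\Omega}*\kk_B[2]\cong\kk_{\{0\}}$. Since $\varpi_!$ respects convolution, $\mathcal J$ is inverse to $\kk_\Omega$.

\begin{lemma}\label{lem:ss}
Away from the zero section:
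\begin{enumerate}
\item $\ms(\kk_{A_\pm})\subset\{\pm\eta_z\geq|\eta_x|\}$;
\item $\ms(\kk_\Omega)\subset\{w=v_+(\eta)+v_-(\eta)\}$ and $\ms(\mathcal J)\subset\{w=-v_+(\eta)-v_-(\eta)\}$;
\item $\ms(\K_\pm)\subset\{w=v_\pm(\eta)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $a$ is $1$-Lipschitz, so the closed set $A_\pm$ is invariant under translation by the cone $\{\pm z\geq|x|\}$.

(2) The microsupport of the constant sheaf on a convex set consists of the outward normals if the set is open, and of the inward normals if it is closed. A covector with $\pm\eta_z>|\eta_x|$ is an outward normal of $\widetilde\Omega$ at the point $v_\pm(\eta)$, and then $v_\mp(\eta)=0$. Every other covector is an outward normal at one of the two tips, both of which project to $0\in C$.

(3) By symmetry we consider $\K_+$. Outside the cone $\{\eta_z\geq|\eta_x|\}$ we have $v_+=0$, and the claim follows from (1) and the triangle $\K_+\to\kk_{A_+}\to\kk_{\{0\}}$. On $\{\eta_z>0\}$ we have $v_-=0$, and the claim follows from (1), (2), and the triangles
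\[
\K_+\to\kk_{A_+\cup A_-}\to\kk_{A_-},\qquad\kk_\Omega\to\kk_C\to\kk_{A_+\cup A_-}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twist}}

Let $\K$ be any of the above sheaves on $C$, and let $F\in\T$. By (S3), $\K*F$ is thin and $\msi(\K*F)$ lies over a bounded interval. By (S1), $\K*F$ vanishes outside that interval. So convolution with $\K$ preserves $\T$. Define endofunctors of $\T$ by
\[
P_\pm=\kk_{A_\pm}*(\cdot),\qquad\Phi_\pm=\K_\pm*(\cdot)=\operatorname{fib}(P_\pm\to\operatorname{id}).
\]

A thin sheaf whose microsupport lies in $\{\eta=0\}$ has $\msi=\varnothing$, and so is zero. Together with (S3) and Lemma~\ref{lem:ss}(1), this gives
\[
\kk_C*F=0,\qquad P_+P_-F=0.
\]
Now $\Phi_+\Phi_-F$ is the total fiber of the square with vertices $P_+P_-F$, $P_+F$, $P_-F$, and $F$. Hence, naturally in $F$,
\[
\Phi_+\Phi_-F\cong\big(P_+F\times_FP_-F\big)[-1]\cong\big(\kk_{A_+\cup A_-}*F\big)[-1]\cong\kk_\Omega*F.
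\]
The second isomorphism is Mayer-Vietoris for $A_+\cap A_-=\{0\}$, and the third uses $\kk_C*F=0$. In the same way $\Phi_-\Phi_+F\cong\kk_\Omega*F$. Since $\kk_\Omega$ is invertible, $\Phi:=\Phi_+$ is an autoequivalence of $\T$, with
\[
\Phi^{-1}F\cong\Phi_-(\mathcal J*F).
\]
By (S3) and Lemma~\ref{lem:ss},
\[
\msi(\Phi F)\subset\sigma(\msi(F)),\qquad\msi(\Phi^{-1}F)\subset\sigma^{-1}(\msi(F)).
\]
Applying the second inclusion to $\Phi F$ shows that the first is an equality. \qed

\section{Moving the seam}\label{sec:seam}

In this section $\ve\leq\ve_0$. Recall that $\rho^{\pm1}$ changes $z$ by less than $2$.

\subsection{Locality of the twist}

\begin{lemma}\label{lem:local}
Suppose that $G,G'\in\T$ are $\ve$-thin and isomorphic over $(b,b')$, where $b'-b>6$. Then $\Psi G\cong\Psi G'$ and $\Psi^{-1}G\cong\Psi^{-1}G'$ over $(b+3,b'-3)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:cut} to the common restriction, and call the resulting sheaf $G''\in\T$. Its support lies over a compact subinterval of $(b,b')$. So the morphism provided by the theorem extends to morphisms
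\[
G\longrightarrow G''\longleftarrow G'
\]
on all of $C\times N$. Let $Q\in\T$ be the cone of either one. Then $Q$ vanishes over $(b+1,b'-1)$. By Theorem~\ref{thm:twist}, $\msi(\Psi^{\pm1}Q)$ is empty over $(b+3,b'-3)$, so $\Psi^{\pm1}Q$ vanishes there by (S1). Thus both morphisms become isomorphisms over $(b+3,b'-3)$ after applying $\Psi^{\pm1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:seam}}

We note that a sheaf with $\msi=\Lambda_\pm$ is $\ve$-thin over the cylinder, and that $\Lambda_+=\rho(\Lambda_-)$ over $(-90,90)$.

\run{From $-40$ to $40$.} Let $(F_-,G,F_+)$ be a quantization with seam $-40$. Applying Theorem~\ref{thm:cut} to $F_+$ over $(-50,60)$, we get $G_+\in\T$ with $G_+\cong F_+$ over $(-49,59)$. Put $G'=\Psi^{-1}G_+$. Then $\msi(G')=\Lambda_-$ over $(-47,57)$.

Over $(-45,-35)$ we have $G_+\cong F_+\cong\Psi G$. Lemma~\ref{lem:local} gives
\[
G'\cong G\cong F_-\quad\text{over }(-42,-38).
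\]
Glue $F_-$ on $\{z<-38\}$ to $G'$ over $(-42,50)$. The result is a sheaf $F'_-$ on $\{z<50\}$ with $\msi(F'_-)=\Lambda_-$. Over $(35,45)$ we have $G'\cong F'_-$ and $\Psi G'\cong G_+\cong F_+$. So $(F'_-,G',F_+|_{\{z>30\}})$ is a quantization with seam $40$.

\run{From $40$ to $-40$.} The argument is the same, with the roles of $(F_-,\Psi)$ and $(F_+,\Psi^{-1})$ exchanged.

\run{Isotopies.} The open sets
\[
O_-=M_-\cap\{z<20\},\qquad O_+=M_+\cap\{z>-20\}
\]
cover $M_\ve$. A Legendrian isotopy extends to a compactly supported contact isotopy. By a partition of unity, its time-one map is a finite composition of time-one maps of contact isotopies with compact support in $O_-$ or in $O_+$. It suffices to treat one of these.

Suppose the support lies in $O_-$. Choose a quantization $(F_-,G,F_+)$ with seam $40$. Extend the isotopy by the identity to $S^*(E_-\times N)$, and apply (S4) to $F_-$. The new sheaf has the required microsupport and is unchanged on $\{z>20\}$. Moreover $\Lambda_+$ is unchanged on $\{z>30\}$. Keeping $G$ and $F_+$, we obtain a quantization of the new Legendrian. If the support lies in $O_+$, use the seam $-40$ and apply (S4) to $F_+$. \qed

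\section{Proofs of the corollaries}\label{sec:cor}

\subsection{Failure of the $h$-principle}

\begin{proof}[Proof of Corollary~\ref{cor:hp}]
Take the tight contact manifold of Theorem~\ref{thm:main}. By the existence theorem of \cite{BEM15}, its contact structure is homotopic to an overtwisted one, relative to a neighborhood of the boundary and of the plastikstufe. A tight structure is not contactomorphic to an overtwisted one.
\end{proof}

\subsection{Aspherical cores}

We first prove a converse to Theorem~\ref{thm:thin}. Write $\widetilde N$ for the universal cover of $N$.

\begin{prop}\label{prop:aspherical}
Suppose that $\widetilde N$ is diffeomorphic to $\R^{n-1}$. If $(X',\alpha')$ is a connected overtwisted $3$-manifold and $\ve>0$, then $X'\times D^*_\ve\widetilde N$ is overtwisted.
\end{prop}

\begin{proof}
Choose a Darboux ball in $X'$ disjoint from an overtwisted disk, containing the unknot $U_0$ with front $z=\pm(1-x^2)^{3/2}$. Since the complement of $U_0$ is overtwisted, $U_0$ destabilizes. So there is a Legendrian isotopy $U_t$, $t\in[0,1]$, such that $U_1$ has a zigzag. Fix a ball $B\subset\widetilde N$. By shrinking the zigzag within a fixed Darboux ball, we arrange that $U_1\times B$ has a loose chart in $X'\times D^*_\ve B$.

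For a function $\chi:\widetilde N\to[0,1]$, the family of knots $U_{\chi(q)}$ lifts uniquely to a Legendrian in $X'\times T^*\widetilde N$. On this lift $|p|\leq c\,|d\chi|$, where $c$ depends only on the isotopy. Since $\widetilde N$ is complete, there is a compactly supported $\chi$ with $\chi=1$ on $B$ and $c\,|d\chi|<\ve$.

As $\widetilde N\cong\R^{n-1}$, any large metric neighborhood of $\operatorname{supp}\chi$ lies in a smooth closed ball $D$. Choose $\phi:D\to[0,1]$ which equals $1$ near $\operatorname{supp}\chi$, is positive in the interior, vanishes transversally on $\partial D$, and has very small derivative. The front
\[
z=\pm(\phi(q)-x^2)^{3/2},\qquad x^2\leq\phi(q),
\]
consists of two sheets over a ball, joined along a cusp edge. It defines a Legendrian sphere in $X'\times D^*_\ve\widetilde N$. Flattening the front and then shrinking the ball shows that this sphere is the standard unknot. Near $\operatorname{supp}\chi$ it agrees with $U_0\times\widetilde N$. Replacing this part by the lifts of $U_{t\chi(q)}$, $t\in[0,1]$, gives an isotopy to a loose Legendrian. Now apply (F1).
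\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Here $\dim N$ is $2$ or $3$. We use two consequences of geometrization \cite{AFW15}: the group $\pi_1(N)$ is residually finite, and if $N$ is aspherical then $\widetilde N$ is Euclidean space. In the aspherical case, Proposition~\ref{prop:aspherical} shows that every tubular neighborhood has overtwisted universal cover.

Suppose that $N$ is not aspherical. We claim that some finite cover $N_0$ satisfies (C1) or (C2). We may assume that $N$ is orientable. If $\pi_1(N)$ is finite, take $N_0=\widetilde N$, which is a sphere. Otherwise $N$ is a $3$-manifold with $\pi_2(N)\neq0$. Then either $N=S^1\times S^2$, which satisfies (C1), or $N$ is a connected sum of two manifolds with nontrivial fundamental groups. In the latter case, map these groups onto nontrivial finite groups $\Gamma_1$ and $\Gamma_2$, and let $N_0$ be the resulting $(\Gamma_1\times\Gamma_2)$-cover. The graph dual to the lifts of the summing sphere has first Betti number $(|\Gamma_1|-1)(|\Gamma_2|-1)>0$. So some lift is nonseparating, and (C1) holds.

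Next, the constant $s$ of Lemma~\ref{lem:torsion} can be chosen uniformly for all finite covers of $N_0$. Indeed, the kernels $K_t$ are defined on the fundamental groupoid $(\widetilde N\times\widetilde N)/\pi_1(N_0)$, and kernels on this groupoid act on every cover. The proof of Lemma~\ref{lem:torsion} applies there without change: the diagonal is compact, and the slices are copies of $\widetilde N$, on which the twisting is obstructing by Lemma~\ref{lem:obstructing}.

Since $\ve_0=1/(100s)$, the manifold $X\times D^*_{\ve_0}N'$ is tight for every finite cover $N'$ of $N_0$. By residual finiteness, a compact neighborhood of an overtwisted disk in $X\times D^*_{\ve_0}\widetilde N$ would embed in one of these. Hence $X\times D^*_{\ve_0}\widetilde N$ is tight. It contains the universal cover of every sufficiently small tubular neighborhood of the plastikstufe.
\end{proof}

\begin{thebibliography}{MNPS13}

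\bibitem[AFO17]{AFO17} P.~Albers, U.~Frauenfelder, and A.~Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer-Zehnder capacity}, Math. Ann. \textbf{367} (2017).

\bibitem[AFW15]{AFW15} M.~Aschenbrenner, S.~Friedl, and H.~Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[AH09]{AH09} P.~Albers and H.~Hofer, \emph{On the Weinstein conjecture in higher dimensions}, Comment. Math. Helv. \textbf{84} (2009), 429--436.

\bibitem[BEM15]{BEM15} M.~S.~Borman, Y.~Eliashberg, and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015).

\bibitem[BHH23]{BHH23} J.~Breen, K.~Honda, and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[CE12]{CE12} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications \textbf{59}, 2012.

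\bibitem[CMP19]{CMP19} R.~Casals, E.~Murphy, and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[CNE25]{CNE25} R.~Chiang and K.~Niederkr\"uger-Eid, \emph{An overtwisted convex hypersurface in higher dimensions}, Algebr. Geom. Topol. \textbf{25} (2025), 3813--3831.

\bibitem[El89]{El89} Y.~Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. \textbf{98} (1989).

\bibitem[GKS12]{GKS12} S.~Guillermou, M.~Kashiwara, and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012).

\bibitem[Gr85]{Gr85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Gu23]{Gu23} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023).

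\bibitem[HH19]{HH19} K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem[HMP20]{HMP20} L.~Hern\'andez-Corbato, L.~Mart\'in-Merch\'an, and F.~Presas, \emph{Tight neighborhoods of contact submanifolds}, J. Symplectic Geom. \textbf{18} (2020).

\bibitem[Hua16]{Hua16} Y.~Huang, \emph{On plastikstufe, bordered Legendrian open book and overtwisted contact structures}, preprint, 2016.

\bibitem[JT17]{JT17} X.~Jin and D.~Treumann, \emph{Brane structures in microlocal sheaf theory}, arXiv:1704.04291.

\bibitem[KS90]{KS90} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. \textbf{292}, Springer, 1990.

\bibitem[Ku23]{Ku23} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. \textbf{415} (2023).

\bibitem[MNPS13]{MNPS13} E.~Murphy, K.~Niederkr\"uger, O.~Plamenevskaya, and A.~Stipsicz, \emph{Loose Legendrians and the plastikstufe}, Geom. Topol. \textbf{17} (2013).

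\bibitem[MNW13]{MNW13} P.~Massot, K.~Niederkr\"uger, and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013).

\bibitem[MS18]{MS18} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. \textbf{22} (2018).

\bibitem[Mu12]{Mu12} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem[Ni06]{Ni06} K.~Niederkr\"uger, \emph{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[NP10]{NP10} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. \textbf{14} (2010).

\bibitem[NS20]{NS20} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

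\bibitem[Ri09]{Ri09} A.~Ritter, \emph{Novikov-symplectic cohomology and exact Lagrangian embeddings}, Geom. Topol. \textbf{13} (2009).

\bibitem[RS18]{RS18} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. \textbf{54} (2018).

\bibitem[STZ17]{STZ17} V.~Shende, D.~Treumann, and E.~Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. \textbf{207} (2017).

\bibitem[Ta18]{Ta18} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, in Algebraic and analytic microlocal analysis, Springer Proc. Math. Stat. \textbf{269}, 2018.

\end{thebibliography}

\end{document}
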